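\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb,lmodern}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theointro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sq}{\sigma_{q}}
\newcommand{\db}{\bar{\partial}}

\begin{document}
\sloppy
\title[Meromorphic solutions and rational connectedness.]{Meromorphic solutions of nonlinear $q$-difference equations and rational connectedness.}
\author{Claude}
\date{Autonomous unpublished manuscript}

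\begin{abstract}
We prove that a birational $q$-difference system with rational coefficients, with $|q|>1$, has solutions meromorphic on $\C^{*}$ with arbitrary prescribed jets at finitely many inequivalent points if and only if its phase space is rationally connected. This extends Praagman's theorem from linear systems to all birational systems on affine space, among them the $q$-Painlev\'e equations. We then sum divergent formal solutions. When the linearized equation has only positive slopes, we show that the field generated by the formal solution is the function field of a rationally connected variety, and that it has a meromorphic summation which is a morphism of difference fields. An equation of order two shows that the assumption on the slopes cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A differential system has a local solution through every regular initial value, but when the system is nonlinear this solution is rarely meromorphic in the large. For a $q$-difference system $y(qz)=F(z,y(z))$, with $F$ birational in $y$, the difficulty is the opposite one. The system itself continues any solution from a fundamental annulus to the whole of $\C^{*}$. However, this annulus closes up into the compact curve $E:=\C^{*}/q^{\Z}$, so that existence is a global problem from the start.

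Two theorems settle the linear case. Praagman \cite{Pra} proved that a linear system has a basis of solutions meromorphic on $\C^{*}$. Moreover, every formal power series solution is the asymptotic expansion of a meromorphic solution. Such a sum was obtained by Ramis, Sauloy and Zhang \cite{RSZ} through gauge transformations, and by Dreyfus \cite{Dre} through $q$-Borel and $q$-Laplace transformations. The purpose of this paper is to find the nonlinear counterparts of these two theorems.

\begin{center}
$\ast\ast\ast$
\end{center}

We fix $q\in\C$ with $|q|>1$ and write $\sq y(z):=y(qz)$. A typical example is the first $q$-Painlev\'e equation
\[
\sq (y)\,\sq^{-1}(y)=\frac{1}{y}-\frac{1}{zy^{2}}.
\]
For equations of this kind, the constructions in the literature start from the fixed points $0$ and $\infty$ of $z\mapsto qz$. A convergent power series solution extends meromorphically, by an argument going back to Poincar\'e. Other solutions with a given behavior have been built on $q$-invariant regions near these points, see \cite{Jos,JR}. For the operator $z\mapsto z+1$, existence theorems for particular classes of equations can be found in \cite{Yan,Shi,HKLM}. We know of no published result that gives solutions meromorphic on $\C^{*}$ through arbitrary initial values, even for the equation above.

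More generally, let the unknown $y$ range over an algebraic variety $X$, the phase space. Recall that $X$ is rationally connected if any two general points are joined by a rational curve. All rational varieties have this property. Our main result is the following, see Theorem~\ref{theo1}.

\begin{theointro}
Consider a birational $q$-difference system on a variety $X$, with coefficients in $\C(z)$. The following statements are equivalent.
\begin{enumerate}
\item The variety $X$ is rationally connected.
\item Given points $a_{1},\dots,a_{l}\in\C^{*}$, pairwise distinct modulo $q^{\Z}$, and a formal germ with values in $X$ at each of them, there exists a solution, meromorphic on $\C^{*}$, that agrees with these germs up to any prescribed order.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for arbitrary coefficients meromorphic on $\C^{*}$.
\end{theointro}

There is no assumption on the order of the system, on its integrability, or on its behavior at $0$ and $\infty$. Praagman's theorem is the case $X=\mathrm{GL}_{m}$.

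The solutions are found as sections of a fibration over $E$ which is in general neither algebraic nor proper. We produce them by grafting many rational curves onto a smooth section. This technique comes from Donaldson \cite{Don} and Gournay \cite{Gou}. For approximation of sections of algebraic fibrations, we refer to \cite{HT,BW,DGX,Wu}. Grafting along a fine grid, so that the defect of holomorphy cancels weakly, is also used in \cite{Sta}. We claim no originality for this method, but we prove in full the version that we need. The converse implication rests on the pseudoeffectivity of the canonical bundle of a non-uniruled variety \cite{BDPP}.

In \S\ref{sec2}, we first deduce that many difference fields can be realized by meromorphic functions. We then turn to summation, see Theorem~\ref{theo2}.

\begin{theointro}
Let $K$ be the field generated, over the convergent Laurent series, by a formal solution of a birational $q$-difference system. Assume that the linearization of $K$ has only positive slopes. Then $K$ is the function field of a rationally connected variety. Moreover, for every nonempty open set $D\subset E$, there is a morphism of difference fields $S$ from $K$ to the meromorphic germs on a punctured neighborhood of $0$, such that $S(g)$ is asymptotic to $g$ along the $q$-spirals outside $D$, for all $g\in K$.
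\end{theointro}

The assumption always holds for solutions of linear equations. Our sums are neither explicit nor unique, and in the linear case \cite{Dre,RSZ} give finer information on the poles. For nonlinear equations, however, $D$ cannot be replaced by a finite set. Nor can the assumption be dropped: in \S\ref{sec23} we give a formal solution with no meromorphic sum at all. We do not know whether the assumption is necessary in every case.

\section{Meromorphic solutions of birational $q$-difference systems.}\label{sec1}

In \S\ref{sec11}, we define birational systems and interpret their solutions as sections over $E$. In \S\ref{sec12}, we explain how to turn a smooth section into a holomorphic one. The main theorem is proved in \S\ref{sec13}.

\subsection{Definition of birational systems and of their solutions.}\label{sec11}

Let $p:\C^{*}\to E$ be the projection. We write $\M(\C^{*})$ for the field of meromorphic functions on $\C^{*}$, and $\M(\C^{*},0)$ for the field of germs of meromorphic functions on punctured neighborhoods of $0$. Let $k$ be a subfield of one of these two fields, with $\C\subset k$ and $\sq k=k$. For a variety $X$ over $k$, we denote by $X^{\sigma}$ the variety obtained by applying $\sq$ to the coefficients of its equations. If $g$ is a formal series, $g^{[J]}$ is the sum of its terms of degree at most $J$.

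\begin{defi}\label{defi1}
(1) A \emph{birational system} over $k$ is a pair $(X,F)$, where $X$ is a smooth, projective, geometrically connected variety over $k$, and $F:X\dashrightarrow X^{\sigma}$ is a birational map. We denote by $U\subset X$ the largest open set on which $F$ is an open immersion.

(2) A \emph{solution} in a difference field $L\supset k$ is a point $y\in U(L)$ such that $\sq y=F(y)$.

(3) Assume that $k\subset\M(\C^{*})$, and endow $L_{a}:=\C((z-a))$ with its $(z-a)$-adic topology. The system satisfies \emph{weak approximation} if, for all $a_{1},\dots,a_{l}\in\C^{*}$ with distinct images in $E$, the solutions in $\M(\C^{*})$ are dense in $\prod_{j}X(L_{a_{j}})$.
\end{defi}

Up to birational equivalence, such a system is the same thing as a finitely generated regular extension $k(X)$ of $k$, with an automorphism that extends $\sq$. Since $X$ is smooth, the points of any nonempty Zariski open subset are dense in $X(L_{a})$. Weak approximation is therefore a birational property.

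Rational connectedness and uniruledness are always understood over an algebraic closure. We will use the following facts about smooth projective varieties in characteristic zero.
\begin{itemize}
\item[(R1)] Both properties are constant in smooth projective families over a connected base \cite[IV.1.10, IV.3.11]{Kol}.
\item[(R2)] A rationally connected complex variety is simply connected \cite[Corollary 4.18]{Deb}. Each of its points lies on a very free curve, that is, a map $\phi$ from $\PP^{1}$ along which the tangent bundle is ample \cite[IV.3.9]{Kol}.
\item[(R3)] A rationally connected variety over $\C((t))$ has a rational point \cite[Th\'eor\`eme 7.5]{CT}.
\item[(R4)] A variety $X$ has a maximal rationally connected quotient $X\dashrightarrow Y$, defined over the same field and unique up to birational equivalence \cite[IV.5]{Kol}. The variety $Y$ is not uniruled \cite[Corollary 1.4]{GHS}, and it is a point if and only if $X$ is rationally connected.
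\item[(R5)] The canonical bundle of a non-uniruled complex variety is pseudoeffective \cite{BDPP}.
\end{itemize}
By the uniqueness in (R4), a birational system on $X$ induces one on $Y$.

We need coordinates around a formal point.

\begin{lem}\label{lem1}
Let $X$ be a smooth projective variety of dimension $n$ over $\C(\{t\})$, let $\hat{y}\in X(\C((t)))$, and let $X'$ be a Zariski neighborhood of $\hat{y}$. After shrinking $X'$ to an affine neighborhood, there exist regular functions $u=(u_{1},\dots,u_{n})$ on $X'$ and a point $\eta(t,u)$ of $X'$ with coordinates in $\C\{t,u\}[t^{-1}]$, such that
\[
\hat{u}:=u(\hat{y})\in t\,\C[[t]]^{n},\qquad u(\eta)=u,\qquad \eta(t,\hat{u})=\hat{y}.
\]
We may also require that, for every holomorphic germ $u(t)$ with $u(0)$ small, the point $\eta(t,u(t))$ belongs to a given $t$-adic neighborhood of $\hat{y}$.
\end{lem}

We call $\eta$ a \emph{chart} at $\hat{y}$. For small $t\neq0$, the map $\eta(t,\cdot)$ is an open embedding of a fixed ball of $\C^{n}$ into the fiber of $X'$ at $t$.

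\begin{proof}
By resolution of singularities, $X$ has a regular projective model over $\C\{t\}$. The point $\hat{y}$ extends to a section over $\C[[t]]$. Let $(\mathcal{O},\mathfrak{m})$ be the local ring of the model at the closed point of this section. Then $t\notin\mathfrak{m}^{2}$, so $t$ belongs to a regular system of parameters $t,u_{1},\dots,u_{n}$. By the implicit function theorem, $\mathcal{O}$ embeds in $\C\{t,u\}$, and evaluation at $\hat{y}$ is the substitution $u=\hat{u}$.

The coordinates of $X'$ are quotients $g_{1}/g_{2}$ of elements of $\mathcal{O}$, with $g_{2}(t,\hat{u})\neq0$. Introduce new coordinates $u'$ by $u=\hat{u}^{[J]}+t^{J}u'$. If $J$ exceeds the order of $g_{2}(t,\hat{u})$, then $g_{2}$ becomes a power of $t$ times a unit of $\C\{t,u'\}$. This proves the first assertion. A second substitution of the same type forces the previous coordinates to be congruent to their values at $\hat{y}$ modulo $t^{J}$. This proves the second one.
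\end{proof}

Let $(X,F)$ be a birational system. It involves finitely many coefficients. These are meromorphic on a domain $\Delta^{*}$, which is either $\C^{*}$ or a punctured disc. Outside a closed discrete set $\Sigma\subset\Delta^{*}$, evaluation of the coefficients gives a holomorphic family of connected projective manifolds $X_{z}$, nonempty Zariski open sets $U_{z}\subset X_{z}$, and open immersions $F_{z}:U_{z}\to X_{qz}$. We denote by $\mathcal{U}$ the union of the $U_{z}$.

Choose a circle $C=\{|z|=r\}$ such that $C$ and $qC$ lie in $\Delta^{*}\setminus\Sigma$, and put $A:=\{r<|z|<|q|r\}$. Let $\mathcal{X}\to A$ be a complex manifold that coincides with the family $(X_{z})$ outside finitely many points of $A$. At such a point $a$, we will use either a projective model, or the product of a disc and a ball, attached over the punctured disc by a chart with $t=z-a$.

Let $N$ be a thin annulus around $C$. We glue $\mathcal{U}|_{N}$ to $\mathcal{X}$, by the identity over $|z|>r$ and by $F$ over $|z|<r$. The result is a complex manifold with a holomorphic map
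\begin{equation}\label{eqZ}
\pi:Z\longrightarrow E.
\end{equation}
It is Hausdorff, because two points of one fiber always lie in a common piece.

\begin{lem}\label{lem2}
A holomorphic section of $Z$ defines a solution in $\M(\C^{*},0)$. If $k\subset\M(\C^{*})$, this solution is meromorphic on $\C^{*}$.
\end{lem}

\begin{proof}
The section gives a point $y$ of $X$ whose coordinates are meromorphic near $\overline{A}$. It satisfies $y(z)\in U_{z}$ and $y(qz)=F_{z}(y(z))$ near $C$. By connectedness, no meromorphic continuation of $y$ is contained in the locus where $F$ or $F^{-1}$ is undefined. Hence the equation and its inverse continue $y$ from each annulus to the neighboring ones.
\end{proof}

\subsection{Grafting rational curves.}\label{sec12}

We use the flat local coordinate $w=\log z$ on $E$ and write $\db=\partial/\partial\bar{w}$. The following example contains the idea of the construction.

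\begin{ex}\label{ex1}
Let $t$ be a continuous function on the disc $|w-w_{0}|\leq\rho$, such that $\db t$ is equal to a constant $\gamma$ in the interior. Then
\[
\tilde{t}(w):=t(w)-\gamma\,\overline{(w-w_{0})}+\frac{\gamma\rho^{2}}{w-w_{0}}
\]
is a holomorphic map from the open disc to $\PP^{1}$, with the same boundary values as $t$.
\end{ex}

\begin{propo}\label{propo1}
Let $\pi:Z\to E$ be a holomorphic submersion. Let $B\subset E$ be a nonempty open set over which the fibers are rationally connected projective manifolds of dimension $n\geq1$. Let $s$ be a smooth section, holomorphic outside a compact subset of $B$. Then $s$ is a uniform limit on $E\setminus B$ of global holomorphic sections of $\pi$.
\end{propo}

\begin{proof}
\emph{Step 1. Vector fields with rational trajectories.} Let $b\in B$. By (R2), there is a very free curve $\phi:\PP^{1}\to Z_{b}$ with $\phi(0)=s(b)$. Since $H^{1}(\phi^{*}TZ_{b}(-2))=0$, the deformations of $\phi$ that fix $\phi(0)$ realize all tangent vectors close to $\phi'(0)$. We can therefore find $n$ very free curves through $s(b)$ whose tangent vectors form a basis of $T_{s(b)}Z_{b}$.

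Let $\phi$ be one of them. We have $H^{1}(\phi^{*}TZ(-1))=0$. Hence the space of holomorphic maps $\PP^{1}\to Z$ is smooth at $\phi$, and evaluation at $0$ is a submersion onto an open subset of $Z$. Each of these maps lands in a fiber of $\pi$. Take a local section of the evaluation, and restrict it to a hypersurface through $s(b)$ transverse to $\phi'(0)$. We obtain a holomorphic map over $E$,
\[
(w,t,v)\longmapsto\Phi(w,t,v)\in Z,
\]
defined for $w$ near $b$, for $v$ near $0$ in $\C^{n-1}$, and for \emph{all} $t\in\PP^{1}$. For small $t$, it is a system of coordinates around $s(b)$. We call $\Phi$ a rational chart, and we attach to it the vector field $\partial/\partial t$.

\emph{Step 2. An equation with controls.} Let $V$ be the pullback by $s$ of the vertical tangent bundle, endowed with any holomorphic structure. Using a partition of unity on $E$, we construct a smooth map $\psi$ over $E$, from a neighborhood of $s(E)$ to $V$, which is holomorphic on the fibers, vanishes on $s(E)$, and has the identity as vertical differential there. It is a diffeomorphism from a neighborhood of $s(E)$ onto a neighborhood of a disc bundle $\{|u|\leq\delta_{0}\}$. For a section $y$ close to $s$ and $u=\psi(y)$, the chain rule gives
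\begin{equation}\label{eq1}
\db u=a(w,u)+\psi_{*}(\db y).
\end{equation}
Here $a$ is smooth and holomorphic in $u$, and $a(\cdot,0)$ is supported in a nonempty compact set $Q\subset B$.

By Step 1, there are finitely many rational charts $\Phi_{\alpha}$ and open sets $W_{\alpha}\Subset B$ with the following properties, after decreasing $\delta_{0}$. The image $e_{\alpha}(w,u)$ under $\psi$ of the vector field of $\Phi_{\alpha}$ is defined for $w\in\overline{W_{\alpha}}$ and $|u|\leq\delta_{0}$. For every $w$ in a neighborhood $W$ of $Q$, the vectors $e_{\alpha}(w,0)$ with $w\in W_{\alpha}$ span $V_{w}$.

We call \emph{control} a family $c=(c_{\alpha})$ of bounded measurable functions, with $c_{\alpha}$ compactly supported in $W_{\alpha}$. We set
\[
G(u,c):=a(\cdot,u)+\sum_{\alpha}c_{\alpha}\,e_{\alpha}(\cdot,u).
\]
Every smooth section of $V$ with compact support in $W$ is of the form $\sum c_{\alpha}e_{\alpha}(\cdot,0)$ for a smooth control. In particular, $G(0,c^{0})=0$ for some smooth control $c^{0}$.

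The operator $\db-\partial_{u}G(0,c^{0})$ is a complex linear Cauchy--Riemann operator on $V$. It is Fredholm from the Sobolev space $W^{1,4}$ to $L^{4}$. By Serre duality, its cokernel is dual to a space of holomorphic sections, and a nonzero holomorphic section cannot vanish on $W$. Thus there are smooth controls $c^{1},\dots,c^{d}$ such that the sections $\sum_{\alpha}c^{i}_{\alpha}e_{\alpha}(\cdot,0)$ span the cokernel.

For $x=(u,\lambda)$ in a small ball of the Banach space $\mathcal{E}:=C^{0}(E,V)\times\C^{d}$, put
\[
c(\lambda):=c^{0}+\sum_{i}\lambda_{i}c^{i},\qquad G_{\infty}(x):=G(u,c(\lambda)).
\]
Let $G'$ be the differential of $G_{\infty}$ at $0$. The operator $x\mapsto\db u-G'x$, from $W^{1,4}\times\C^{d}$ to $L^{4}$, is Fredholm and onto. Let $R$ be a bounded right inverse. By Rellich's theorem, $R$ is compact as a map $L^{4}\to\mathcal{E}$.

\emph{Step 3. Concentration of the controls on disjoint discs.} In the interior of a fundamental parallelogram of $E$, choose pairwise disjoint closed discs, one for each index $\alpha$, each occupying the same fraction $\theta$ of the area. Divide $E$ into $\nu^{2}$ parallelograms similar to this one, and reproduce the configuration in each of them. For a smooth control $c$, let $(\Pi_{\nu}c)_{\alpha}$ be equal to $\theta^{-1}c_{\alpha}(w_{0})$ on each small disc of index $\alpha$ and center $w_{0}$, and to $0$ elsewhere. For large $\nu$, this is a control. The $\Pi_{\nu}c$ are uniformly bounded, and Riemann sums show that they tend weakly to $c$.

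Put $G_{\nu}(x):=G(u,\Pi_{\nu}c(\lambda))$ and, for large $\nu\leq\infty$,
\[
T_{\nu}(x):=R\big(G_{\nu}(x)-G'x\big).
\]
On the ball $\|x\|\leq\delta_{0}$, the maps $T_{\nu}$ are uniformly Lipschitz and take their values in a fixed compact convex set $\mathcal{K}_{0}\subset\mathcal{E}$ containing $0$. For each $x$, the sequence $G_{\nu}(x)$ tends weakly to $G_{\infty}(x)$ in $L^{4}$. As $R$ is compact, $T_{\nu}\to T_{\infty}$ pointwise, hence uniformly on compact sets.

We have $T_{\infty}(x)=O(\|x\|^{2})$. Choose $\delta\leq\delta_{0}$, as small as we like, such that $\|T_{\infty}(x)\|\leq\delta/2$ for $\|x\|\leq\delta$. For large $\nu$, the map $T_{\nu}$ sends $\mathcal{K}_{0}\cap\{\|x\|\leq\delta\}$ into itself. Schauder's theorem gives a fixed point $(u,\lambda)$. It satisfies $u\in W^{1,4}$, $|u|\leq\delta$, and
\[
\db u=G(u,\Pi_{\nu}c(\lambda)).
\]

\emph{Step 4. Grafting.} Let $y:=\psi^{-1}(u)$. By \eqref{eq1}, this continuous section is holomorphic outside finitely many disjoint closed discs contained in $B$. On such a disc, of index $\alpha$, we have $y=\Phi_{\alpha}(w,t(w),v(w))$, with $\db v=0$ and $\db t$ constant. There, we replace $y$ by $\Phi_{\alpha}(w,\tilde{t}(w),v(w))$, with $\tilde{t}$ as in Example~\ref{ex1}. The new section is continuous, and holomorphic outside finitely many circles. By Morera's theorem it is holomorphic. On $E\setminus B$ it is still equal to $\psi^{-1}(u)$, with $|u|\leq\delta$.
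\end{proof}

\subsection{Main result.}\label{sec13}

\begin{theo}\label{theo1}
Let $(X,F)$ be a birational system over $k\subset\M(\C^{*})$.
\begin{enumerate}
\item If $X$ is rationally connected, the system satisfies weak approximation. In particular, it has solutions meromorphic on $\C^{*}$.
\item If $k=\C(z)$ and the system satisfies weak approximation, then $X$ is rationally connected.
\end{enumerate}
\end{theo}

For the second part, and again in \S\ref{sec22}, we need the following form of (R5).

\begin{lem}\label{lem3}
Let $M$ be a non-uniruled complex projective manifold of dimension $d\geq1$. There is a finite, absolutely continuous measure $\mu$ on $M$ with the following property. For every domain $\Omega\subset\C^{d}$ and every meromorphic map $f:\Omega\dashrightarrow M$ of generic rank $d$, the density of $f^{*}\mu$ is $e^{\varphi}$, where $\varphi$ is plurisubharmonic and not identically $-\infty$. In particular, for every polydisc $P\subset\Omega$ with center $x$,
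\begin{equation}\label{eq2}
e^{\varphi(x)}\operatorname{vol}(P)\leq\int_{P}f^{*}\mu.
\end{equation}
\end{lem}

\begin{proof}
By (R5), the canonical bundle has a singular metric with plurisubharmonic local weights. This metric is a volume form $\mu$ whose local densities are the exponentials of the weights. They are locally bounded, so $\mu$ is finite. Where $f$ is holomorphic, $\varphi$ is the pullback of a weight plus $\log|\operatorname{Jac}f|^{2}$. It extends across the indeterminacy locus, which has codimension at least two. Finally, \eqref{eq2} is the mean value inequality for $e^{\varphi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
(1) We may assume that $\dim X\geq1$. The sets $X(L_{a})$ are nonempty by (R3). Let $O_{j}\subset X(L_{a_{j}})$ be nonempty open sets. We look for a solution that belongs to all of them.

The equation identifies a dense open subset of $X(L_{a})$ with a dense open subset of $X(L_{qa})$. We may therefore move each $a_{j}$ along its $q$-spiral. Choose $C$ such that $C$ and $qC$ avoid $\Sigma$ and these spirals, and move the $a_{j}$ into $A$. Add to the list the remaining points $a$ of the finite set $\Sigma\cap A$, with the open sets $X(L_{a})$.

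For each $j$, take a chart at a point of $O_{j}$ that satisfies the last assertion of Lemma~\ref{lem1} for $O_{j}$. Use these charts to build the manifold $Z$ of \eqref{eqZ}. Then $\pi$ is a submersion. By (R1), its fibers over $B:=p(A\setminus\{a_{1},\dots,a_{l}\})$ are rationally connected. By Lemma~\ref{lem2}, any holomorphic section of $Z$ gives the desired solution. By Proposition~\ref{propo1}, it is enough to find a smooth section that is holomorphic near $p(C)$ and near the $p(a_{j})$.

Near $a_{j}$, we take the section $u=0$ of the chart. The map $\mathcal{U}|_{C}\to C$ is a real analytic submersion with nonempty connected fibers, so it has a smooth section. Approximate this section in the $C^{1}$ topology by a real analytic map $g:C\to\mathcal{U}|_{C}$. The projection of $g$ is a real analytic diffeomorphism of $C$. Composing $g$ with its inverse, we get a real analytic section, which extends holomorphically to a neighborhood of $C$.

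Remove from $E$ small open neighborhoods of $p(C)$ and of the $p(a_{j})$. What remains is a compact surface with boundary, over which $Z$ is a locally trivial bundle. By (R2), its fiber is connected and simply connected. There is thus no obstruction to extending our section from the boundary. This proves (1).

(2) Suppose that $X$ is not rationally connected. Consider the system induced on the quotient $Y$ of (R4), of dimension $n\geq1$. From now on, $F$ and $\mathcal{U}$ refer to this system. Let $\mathcal{Y}\to\PP^{1}$ be a smooth projective model of $Y$. We regard $F$ as a birational transformation of $\mathcal{Y}$ above $z\mapsto qz$.

Choose two general points $a_{1},a_{2}$ of the unit circle, whose spirals avoid $\Sigma$. Apply weak approximation on $X$ and project to $Y$. We find that every pair $(x_{1},x_{2})$ in a dense Zariski open subset of $Y_{a_{1}}\times Y_{a_{2}}$ is of the form $(y(a_{1}),y(a_{2}))$ for a solution $y$.

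A solution lies in $\mathcal{U}$ outside a closed discrete subset of $\C^{*}$. Hence, for some rational $r\in(|q|^{-1},1)$, it is a holomorphic section of the manifold \eqref{eqZ} built from $\mathcal{Y}|_{A}$. For each $r$, these sections form a complex space with countable topology, on which evaluation is holomorphic \cite[\S10]{Dou}. All solutions are therefore parametrized by countably many complex manifolds.

For almost every $x_{1}\in Y_{a_{1}}$, all the maps $F^{-m}$, $m\geq1$, are holomorphic at $x_{1}$. By Sard's theorem, we can choose a pair $(x_{1},x_{2})$ as above, with such an $x_{1}$, that is a regular value of the evaluation on each of our manifolds. We obtain a holomorphic family of solutions $y_{c}$, with $c$ in a neighborhood of a closed polydisc $\overline{P}\subset\C^{n}$, such that
\[
y_{c}(a_{1})=x_{1}\ \text{ for all }c,\qquad c\longmapsto y_{c}(a_{2})\ \text{ is an open embedding}.
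\]
The map $f(z,c):=y_{c}(z)\in\mathcal{Y}$ is holomorphic near $\overline{A}\times\overline{P}$ and has generic rank $n+1$. By the equation, it extends to a meromorphic map on $\C^{*}\times P$. The fibers of $f$ on the compact set $\overline{A}\times\overline{P}$ have a bounded number of connected components \cite[Theorem 3.14]{BM}. As $F$ is birational, there is an integer $N_{0}$ such that almost every point of $\mathcal{Y}$ has at most $N_{0}$ preimages in $\C^{*}\times P$.

Let $T\to\PP^{1}$ be a double cover, branched at four nonzero points above which $\mathcal{Y}$ has smooth fibers. The manifold $M:=\mathcal{Y}\times_{\PP^{1}}T$ is not uniruled. Indeed, its rational curves lie in the fibers over the elliptic curve $T$, and the general fiber is not uniruled. For a small disc $\Delta_{0}$ around $0$, we identify $\mathcal{Y}|_{\Delta_{0}}$ with an open subset of $M$.

Let $e^{\varphi}$ be the density of $f^{*}\mu$ on $(\Delta_{0}\setminus\{0\})\times P$, as in Lemma~\ref{lem3}. Its integral is at most $N_{0}\,\mu(M)$. By \eqref{eq2}, we have $e^{\varphi(z,c)}=O(|z|^{-2})$ as $z\to0$, for each $c\in P$. Hence, for almost every $c$, the function
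\[
z\longmapsto\varphi(z,c)+2\log|z|
\]
extends to a subharmonic function near $0$, which is not identically $-\infty$.

On the other hand, let $z_{m}:=q^{-m}a_{1}$. The map $f$ is holomorphic near $\{z_{m}\}\times P$ and constant on this set, so its Jacobian vanishes there. Thus $\varphi(z,c)\leq2\log|z-z_{m}|+O(1)$ near $z_{m}$. The Riesz measure of our subharmonic function has mass at least $2$ at each $z_{m}$ with $m$ large. Since $z_{m}\to0$, this contradicts its local finiteness.
\end{proof}

\begin{rem}
Birationality cannot be omitted in (1). A nonzero solution of $\sq y=y^{2}$ that is meromorphic on $\C^{*}$ has neither zeros nor poles, since its order at any point is divisible by every power of $2$.
\end{rem}

\section{Applications}\label{sec2}

In \S\ref{sec21}, we state Theorem~\ref{theo1} for systems on affine space and for difference fields. In \S\ref{sec22}, we sum divergent solutions, and in \S\ref{sec23} we show the limits of such a summation.

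\subsection{Prescribing initial data and algebraic relations.}\label{sec21}

Taking $X=\PP^{n}$, we obtain the following statement.

\begin{coro}\label{coro1}
Let $F$ be a birational transformation of affine $n$-space with coefficients in $\M(\C^{*})$. Let $a_{1},\dots,a_{l}\in\C^{*}$ be pairwise distinct modulo $q^{\Z}$, let $\hat{y}_{j}\in\C((z-a_{j}))^{n}$, and let $J\in\Z$. There exists $y\in\M(\C^{*})^{n}$ such that
\[
y(qz)=F(z,y(z)),\qquad y=\hat{y}_{j}+O\big((z-a_{j})^{J}\big)\quad\text{for all }j.
\]
\end{coro}

This applies to all $q$-Painlev\'e equations \cite{Sak}, which are birational transformations of the plane. Applied to the matrix equation $\sq Y=BY$ with $Y(a_{1})=\mathrm{Id}$, it gives Praagman's theorem.

\begin{coro}\label{coro2}
Let $(X,F)$ be a birational system over $\C(z)$, with $X$ rationally connected, and let $K$ be its function field. If the fixed field of $\sq$ in $K$ is $\C$, there is an embedding of difference fields $K\to\M(\C^{*})$ over $\C(z)$.
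\end{coro}

\begin{proof}
Regard $F$ as a birational transformation of a projective model $\mathcal{X}\to\PP^{1}$. It has no nonconstant invariant rational function. By \cite[Th\'eor\`eme 4.1]{AC}, a very general point of $\mathcal{X}$ then has a Zariski dense orbit, and we may assume that this orbit stays in $\mathcal{U}$. By Theorem~\ref{theo1}, some solution $y$ passes through this point, hence through its whole orbit. It lies in no proper subvariety of $X$, so $g\mapsto g(y)$ is the required embedding.
\end{proof}

\subsection{Summation of divergent solutions.}\label{sec22}

In this subsection, $k=\C(\{z\})$ and $\hat{k}=\C((z))$. Let $K$ be a finitely generated extension of $k$, contained in $\hat{k}$, with $\sq K=K$. The coordinates of a formal solution of a birational system generate such a field. Conversely, $k$ is algebraically closed in $\hat{k}$, so $K$ is the function field of a birational system $(X,F)$. The inclusion $K\subset\hat{k}$ is then a formal solution $\hat{y}$, lying above the generic point of $X$.

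\begin{defi}\label{defi2}
(1) The \emph{linearization} of $K$ is the $\hat{k}$-vector space $\Omega_{K}:=\Omega_{K/k}\otimes_{K}\hat{k}$, with the bijection $\sq(a\,dg):=\sq(a)\,d(\sq g)$. We say that $K$ \emph{has positive slopes} if $\sq^{-m}\omega$ tends $z$-adically to $0$ as $m\to+\infty$, for every $\omega\in\Omega_{K}$.

(2) Let $D\subset E$ be open, $f\in\M(\C^{*},0)$ and $g\in\hat{k}$. We write $f\sim_{D}g$ if, for every $J$, we have $f(z)-g^{[J]}(z)=O(z^{J+1})$ as $z\to0$ with $p(z)\notin D$.
\end{defi}

The property of having positive slopes passes to composita, and to subfields $K_{0}\supset k$ with $\sq K_{0}=K_{0}$, since $\Omega_{K_{0}}\to\Omega_{K}$ is injective. Suppose that $K$ is generated by the $\sq^{j}g$, $j\in\Z$, and that
\begin{equation}\label{eq3}
dg=\sum_{i=1}^{n}c_{i}\,\sq^{i}(dg),\qquad c_{i}\in z\,\C[[z]].
\end{equation}
This is an equation whose Newton polygon has only positive slopes, with the conventions of \cite{Dre}. Then $K$ has positive slopes. Indeed, the $\C[[z]]$-module $\Lambda$ generated by $\sq(dg),\dots,\sq^{n}(dg)$ satisfies $\sq^{-1}\Lambda\subset\Lambda$ and $\sq^{-n}\Lambda\subset z\Lambda$.

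\begin{ex}\label{ex2}
(1) Let $g\in\hat{k}$ be annihilated by a nonzero linear $q$-difference operator over $k$. By the analytic factorization theorem \cite{MZ,Sau}, this operator is a product $P_{1}P_{2}$ over $k$, where $P_{1}$ has no positive slope and $P_{2}$ has only positive slopes. Formal solutions of $P_{1}$ converge, so $P_{2}(g)\in k$ and $P_{2}(dg)=0$. Thus the field generated by finitely many formal solutions of linear equations and their shifts has positive slopes.

(2) The birational equation
\begin{equation}\label{eq4}
y=z+z(\sq y)^{2}+z\,\sq^{2}y
\end{equation}
has a unique solution in $\C[[z]]$. For real $q>1$, its coefficients $a_{j}$ are positive and satisfy $a_{j+1}\geq q^{2j}a_{j}$, so it diverges. Differentiating \eqref{eq4} gives a relation of the form \eqref{eq3}.
\end{ex}

\begin{theo}\label{theo2}
Assume that $K$ has positive slopes.
\begin{enumerate}
\item The variety $X$ is rationally connected.
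\item For every nonempty open set $D\subset E$, there is a morphism of fields $S:K\to\M(\C^{*},0)$, equal to the identity on $k$ and commuting with $\sq$, such that $S(g)\sim_{D}g$ for all $g\in K$.
\end{enumerate}
\end{theo}

If $K$ is generated by a formal solution of a birational system over $\C(z)$, the image of this solution under $S$ solves the same system, and therefore extends meromorphically to $\C^{*}$.

We first put the system in a normal form. We may assume that $n:=\dim X\geq1$.

\begin{lem}\label{lem4}
Assume that $K$ has positive slopes. There is a chart $\eta$ at $\hat{y}$, with values in $U$, in which $\sq^{-1}u=H(z,u)$, where $H\in\C\{z,u\}^{n}$, the map $H(0,\cdot)$ is linear and nilpotent, and $\det\partial_{u}H(z,\hat{u})\neq0$. For small $z\neq0$ and small $u$, we have
\begin{equation}\label{eq5}
F_{z/q}\big(\eta(z/q,H(z,u))\big)=\eta(z,u).
\end{equation}
\end{lem}

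\begin{proof}
Start from any chart with values in $U$. The substitution used in Lemma~\ref{lem1} brings any finite subset of $K$ into $\C\{z,u\}[z^{-1}]$, and it is affine over $k$. We may therefore assume that $\sq^{-1}u=h(z,u)$, where $h$ has entries in this ring. The $du_{i}$ form a basis of $\Omega_{K}$, and $\sq^{-1}(du)=\partial_{u}h(z,\hat{u})\,du$.

Let $\Lambda_{0}$ be the $\C[[z]]$-lattice spanned by the $du_{i}$. By assumption, $\Lambda:=\sum_{m\geq0}\sq^{-m}\Lambda_{0}$ is a lattice, and $\sq^{-1}$ induces a nilpotent endomorphism of $\Lambda/z\Lambda$. As $k$ is dense in $\hat{k}$, this lattice has a basis $B\,du$ with $B\in\mathrm{GL}_{n}(k)$. The matrix
\[
\hat{M}:=\sq^{-1}(B)\,\partial_{u}h(z,\hat{u})\,B^{-1}
\]
then has entries in $\C[[z]]$, and $\hat{M}(0)$ is nilpotent.

Put $u':=z^{-J}B\,(u-\hat{u}^{[2J]})$. For large $J$, these are the coordinates of a new chart. We have $\sq^{-1}\hat{u}=h(z,\hat{u})$, so Taylor's formula gives
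\[
\sq^{-1}u'\equiv q^{J}\hat{M}u'\pmod{z^{J-J_{0}}},
\]
with $J_{0}$ independent of $J$. For $J>J_{0}$, this is the required form. The determinant is nonzero because $\sq^{-1}$ is bijective on $\Omega_{K}$.

Finally, write an element $g\in K$ as a function of $(z,u)$. The two morphisms $K\to\hat{k}[[u-\hat{u}]]$ that send $g$ to $(\sq^{-1}g)(z,u)$ and to $g(z/q,H(z,u))$ agree on $k(u)$, and they agree modulo $u-\hat{u}$. They are equal by Hensel's lemma, which gives \eqref{eq5}.
\end{proof}

Since $H(0,\cdot)$ is linear and nilpotent, we can choose a Hermitian norm, a small ball $\BB\subset\C^{n}$ centered at $0$, and $\varepsilon>0$, such that $\eta$ and $H$ are defined near $\overline{\BB}$ and
\begin{equation}\label{eq6}
H(z,\BB)\subset\tfrac{1}{2}\BB,\qquad\|\partial_{u}H(z,\cdot)\|\leq\tfrac{1}{2}\ \text{ on }\BB,\qquad\text{for }|z|\leq\varepsilon.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo2}]
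(1) The function field of the quotient $Y$ of (R4) also has positive slopes. Suppose that $\dim Y\geq1$, and apply Lemma~\ref{lem4} to this field. Fix a small $z_{0}\neq0$, and let $\mu$ be the measure of Lemma~\ref{lem3} on $Y_{z_{0}}$. The meromorphic maps
\[
f_{m}:=F^{m}\circ\eta(q^{-m}z_{0},\cdot):\BB\dashrightarrow Y_{z_{0}}
\]
are generically injective. By \eqref{eq2}, the densities $e^{\varphi_{m}}$ of $f_{m}^{*}\mu$ are bounded on $\frac{1}{2}\BB$, uniformly in $m$. By \eqref{eq5}, we have $f_{0}=f_{m}\circ H_{m}$, where $H_{m}:=H(q^{1-m}z_{0},\cdot)\circ\dots\circ H(z_{0},\cdot)$. Hence \eqref{eq6} gives
\[
e^{\varphi_{0}}=e^{\varphi_{m}\circ H_{m}}\,|\operatorname{Jac}H_{m}|^{2}=O(4^{-m}).
\]
Thus $\varphi_{0}\equiv-\infty$, a contradiction.

(2) We may assume that $D=p(D_{0})$, where $D_{0}$ is a disc relatively compact in an annulus $A=\{r<|\zeta|<|q|r\}$. Choose $\kappa>1$ such that $\overline{D_{0}}\subset\{\kappa r<|\zeta|<|q|r/\kappa\}$. Let $D_{1}\Subset D_{0}$ be a concentric disc, and put
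\[
N:=\{r/\kappa<|\zeta|<\kappa r\},\qquad A^{+}:=\{r/\kappa<|\zeta|<\kappa|q|r\}\setminus\overline{D_{1}}.
\]
We will take $z=q^{-m}\zeta$, with $m$ large.

\emph{Step 1. A solution outside a disc.} Let $e$ be the order of $\det\partial_{u}H(z,\hat{u})$. For $J\geq e$, set
\[
\tilde{H}(z,v):=H(z,v+\hat{u}^{[J]}(z))-\hat{u}^{[J]}(z/q),\qquad M(\zeta):=\partial_{v}\tilde{H}(q^{-m}\zeta,0).
\]
Then $\tilde{H}(z,0)=O(z^{J+1})$. On $A^{+}$, we have $\|M\|=O(1)$ and $\|M^{-1}\|=O(|q|^{em})$. Here and below, the implied constants may depend on $J$ but not on $m$. We look for a small bounded holomorphic map $v:A^{+}\to\C^{n}$ such that
\begin{equation}\label{eq7}
v(\zeta)=\tilde{H}\big(q^{1-m}\zeta,v(q\zeta)\big)\quad\text{for }\zeta\in N.
\end{equation}
Let us first find a right inverse of the linear part $\mathcal{T}v(\zeta):=v(\zeta)-(Mv)(q\zeta)$, between the spaces of bounded holomorphic maps on $A^{+}$ and on $N$.

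By Runge's theorem, there is a rational function $\chi$, whose only pole is the center of $D_{1}$, with $|1-\chi|\leq1/10$ on $N$ and $|\chi|\leq1/10$ on $qN$. Put
\[
\chi_{l}:=\sum_{j=l}^{2l-1}\binom{2l-1}{j}\chi^{j}(1-\chi)^{2l-1-j}.
\]
Then $|1-\chi_{l}|\leq2^{-l}$ on $N$ and $|\chi_{l}|\leq2^{-l}$ on $qN$. On $A^{+}$, both $|\chi_{l}|$ and $|1-\chi_{l}|$ are at most $\Gamma^{l}$, for a constant $\Gamma$.

A bounded holomorphic map $g$ on $N$ has a Laurent decomposition $g=g_{-}+g_{+}$, where $g_{-}$ is holomorphic on $|\zeta|>r/\kappa$ and $g_{+}$ on $|\zeta|<\kappa r$. Both have norm $O(\|g\|)$. Define
\[
R_{0}g(\zeta):=\chi_{l}(\zeta)\,g_{-}(\zeta)-(1-\chi_{l}(\zeta))\,M(\zeta)^{-1}g_{+}(\zeta/q).
\]
A direct computation gives $\|\mathcal{T}R_{0}-\mathrm{Id}\|=O(2^{-l}|q|^{em})$. Take $l=l_{0}m$, where $2^{l_{0}}>|q|^{e}$. For large $m$, the operator $\mathcal{T}$ then has a right inverse $R$ of norm $O(\Gamma_{1}^{m})$, where $\Gamma_{1}:=\Gamma^{l_{0}}|q|^{e}$ does not depend on $J$.

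Now fix $J\geq e$ with $|q|^{J/2}>\Gamma_{1}$, and put $\rho:=|q|^{-mJ/2}$. Write \eqref{eq7} as $\mathcal{T}v=\mathcal{Q}(v)$. On the closed ball of radius $\rho$, the map $\mathcal{Q}$ has size $O(\rho^{2})$ and Lipschitz constant $O(\rho)$. For large $m$, the map $R\mathcal{Q}$ is therefore a contraction of this ball. Its fixed point solves \eqref{eq7}.

\emph{Step 2. Filling the disc.} Fix such an $m$, with $q^{-m}A^{+}\subset\{|z|<\varepsilon\}$. Let $Z$ be the manifold \eqref{eqZ} for the annulus $q^{-m}A$, over which the family $(X_{z})$ is smooth. By \eqref{eq5} and \eqref{eq7}, the formula $\eta\big(z,v(q^{m}z)+\hat{u}^{[J]}(z)\big)$ defines a holomorphic section of $Z$ outside $p(\overline{D_{1}})$. Cutting off $v$ near $\overline{D_{1}}$, we obtain a smooth section, holomorphic outside a compact subset of $D$.

By part (1), we may apply Proposition~\ref{propo1} with $B=D$. With Lemma~\ref{lem2}, we get a solution $y$ in $\M(\C^{*},0)$ which, on $q^{-m}(\overline{A}\setminus D_{0})$, has the form
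\[
y(z)=\eta(z,u(z)),\qquad u(z)\in\BB.
\]
By \eqref{eq5} and \eqref{eq6}, the same holds for all smaller $z$ with $p(z)\notin D$, and $u(z/q)=H(z,u(z))$.

\emph{Step 3. Asymptotic expansion.} Let now $J$ be arbitrary. Since $H(0,\cdot)$ is linear and nilpotent, there is a norm for which $H(z,\cdot)$ is $\frac{1}{2}|q|^{-J-1}$-Lipschitz on $\BB$ for all small $z$. The quantity $b(z):=|u(z)-\hat{u}^{[J]}(z)|\,|z|^{-J-1}$ then satisfies
\[
b(z/q)\leq\tfrac{1}{2}\,b(z)+O(1)
\]
for small $z$ with $p(z)\notin D$. It is bounded on a fundamental annulus, so it is bounded as $z\to0$. Hence the components of $u$ are asymptotic to those of $\hat{u}$ outside $D$.

It follows that $g(y)\sim_{D}g$ for every regular function $g$ on the affine set $X'$ of the chart. In particular, $g\mapsto g(y)$ is injective. It extends to a morphism $S$ on the fraction field $K$, and the relation $\sim_{D}$ passes to quotients. Finally, $S$ commutes with $\sq$ because $y$ is a solution.
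\end{proof}

\subsection{A formal solution without meromorphic sum.}\label{sec23}

Let $q>1$ be real, and consider the birational equation
\begin{equation}\label{eq8}
y=z+y^{2}+z\,(\sq y+\sq^{-1}y).
\end{equation}
It has a unique solution $\hat{y}=\sum_{j\geq1}a_{j}z^{j}$. The $a_{j}$ are positive and $a_{j+1}\geq q^{j}a_{j}$, so $\hat{y}$ diverges. The linearized operator $z\sq+(2\hat{y}-1)+z\sq^{-1}$ has slopes $-1$ and $1$. By Corollary~\ref{coro1}, the equation has many meromorphic solutions, but we will see that none of them is asymptotic to $\hat{y}$.

\begin{propo}\label{propo2}
There is no solution $y\in\M(\C^{*},0)$ of \eqref{eq8} such that $y(q^{-m}z)\to0$ as $m\to+\infty$ for all $z$ in a nonempty open set.
\end{propo}

\begin{proof}
Suppose that $y$ is such a solution. It extends meromorphically to $\C^{*}$. With $z_{m}:=q^{-m}z$ and $y_{m}:=y(z_{m})$, the equation reads
\begin{equation}\label{eq9}
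y_{m}=y_{m}^{2}+z_{m}(1+y_{m-1}+y_{m+1}).
\end{equation}
We make three observations.

(a) If $|z_{m}|\leq1/10$ and $|y_{m}|\geq\max(2,|y_{m-1}|)$, then $|y_{m+1}|\geq2|y_{m}|$, and the sequence tends to infinity. Consequently, if $y_{m}\to0$ and $|z_{m_{0}}|\leq1/10$, then $|y_{m}|\leq\max(2,|y_{m_{0}}|)$ for all $m\geq m_{0}$.

(b) Let $P$ be the union of the $q$-spirals that contain a pole of $y$. If two consecutive $y_{m}$ are finite at a point, all of them are. Hence $P$ is closed and discrete in $\C^{*}$. Let $a\in P$, and let $d_{m}\geq0$ be the order of the pole of $y_{m}$ at $a$. As no two consecutive $d_{m}$ vanish, there are arbitrarily large $m$ with $d_{m}>0$ and $d_{m}\geq d_{m-1}$. For these, $d_{m+1}=2d_{m}$. By (a), we have $y_{m}\to\infty$ on a punctured neighborhood of $a$.

(c) Let $|z|<1/10$ and $|b_{0}|<1/4$. The map
\[
(b_{j})_{j\geq1}\longmapsto\big(b_{j}^{2}+z_{j}(1+b_{j-1}+b_{j+1})\big)_{j\geq1}
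\]
is a contraction of the set of sequences bounded by $1/4$. Its fixed point $(\beta_{j}(z,b_{0}))_{j\geq1}$ is holomorphic in $(z,b_{0})$ and satisfies $|\beta_{j}|\leq2|z_{j}|$.

Let $\Omega$ be the interior of the set of $z\in\C^{*}\setminus P$ where $y_{m}\to0$. It is nonempty. Let $\Delta\subset\Omega$ be an open disc whose closure lies in $\C^{*}\setminus P$. By (a), the $y_{m}$, $m\geq0$, are uniformly bounded on $\Delta$. By \eqref{eq9}, $y_{m}(1-y_{m})\to0$ uniformly on $\Delta$. Since $\Delta$ is connected and $y_{m}\to0$ at its center, $y_{m}\to0$ uniformly on $\overline{\Delta}$.

For a large $m$, observation (c) gives $y_{m+j}=\beta_{j}(z_{m},y_{m})$ on $\Delta$, for all $j\geq1$. By analytic continuation, these identities hold on a slightly larger disc, independent of $j$. On this disc, $|y_{m+j}|\leq2|z_{m+j}|$. In particular $\overline{\Delta}\subset\Omega$.

It follows that $\Omega$ has no boundary point in $\C^{*}\setminus P$, so $\Omega=\C^{*}\setminus P$. By (b), the set $P$ is empty. Covering a fundamental annulus by finitely many discs, we find that $|y(z)|\leq2|z|$ near $0$. Thus $y$ is holomorphic at $0$, and its Taylor series is $\hat{y}$. This contradicts the divergence of $\hat{y}$.
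\end{proof}

\begin{rem}
In Theorem~\ref{theo2}, the open set $D$ cannot be replaced by a finite set. Let $q>1$, and let $y$ be a meromorphic solution of \eqref{eq4} that is asymptotic to the formal solution, locally uniformly outside finitely many spirals. It has poles arbitrarily close to $0$, since otherwise it would be bounded by the maximum principle. As in (b), the pole orders along one spiral end up doubling. On a punctured neighborhood of a point of this spiral, we then have $|y_{m}|\geq\max(|y_{m-1}|,4q/|z_{m+1}|)$ for some large $m$. By \eqref{eq4}, this inequality implies $|y_{m+1}|\geq2q|y_{m}|$, so it persists. Hence $y_{m}\to\infty$ on an open set, a contradiction.
\end{rem}

\begin{thebibliography}{HKLM}

\bibitem[AC]{AC} E. Amerik and F. Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

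\bibitem[BM]{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem[BW]{BW} O. Benoist and O. Wittenberg, \emph{Tight approximation for rationally simply connected varieties}, arXiv:2503.10564.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in Arithmetic Geometry, Lecture Notes in Math. 2009, Springer, 2011.

\bibitem[Deb]{Deb} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[DGX]{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[Don]{Don} S. K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993).

\bibitem[Dou]{Dou} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier 16 (1966).

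\bibitem[Dre]{Dre} T. Dreyfus, \emph{Building meromorphic solutions of $q$-difference equations using a Borel-Laplace summation}, Int. Math. Res. Not. (2015), arXiv:1401.4564.

\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Gou]{Gou} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012), arXiv:1006.2005.

\bibitem[HKLM]{HKLM} R. Halburd, R. Korhonen, Y. Liu and T. Meng, \emph{On the extension of analytic solutions of first-order difference equations}, arXiv:2502.03955.

\bibitem[HT]{HT} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. 163 (2006).

\bibitem[Jos]{Jos} N. Joshi, \emph{Quicksilver solutions of a $q$-difference first Painlev\'e equation}, arXiv:1306.5045.

\bibitem[JR]{JR} N. Joshi and P. Roffelsen, \emph{Analytic solutions of $q$-$P(A_{1})$ near its critical points}, arXiv:1510.07433.

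\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[MZ]{MZ} F. Marotte and C. Zhang, \emph{Multisommabilit\'e des s\'eries enti\`eres solutions formelles d'une \'equation aux $q$-diff\'erences lin\'eaire analytique}, Ann. Inst. Fourier 50 (2000).

\bibitem[Pra]{Pra} C. Praagman, \emph{Fundamental solutions for meromorphic linear difference equations in the complex plane, and related problems}, J. Reine Angew. Math. 369 (1986).

\bibitem[RSZ]{RSZ} J.-P. Ramis, J. Sauloy and C. Zhang, \emph{Local analytic classification of $q$-difference equations}, Ast\'erisque 355 (2013).

\bibitem[Sak]{Sak} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

\bibitem[Sau]{Sau} J. Sauloy, \emph{La filtration canonique par les pentes d'un module aux $q$-diff\'erences et le gradu\'e associ\'e}, Ann. Inst. Fourier 54 (2004).

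\bibitem[Shi]{Shi} S. Shimomura, \emph{Meromorphic solutions of difference Painlev\'e equations}, J. Phys. A 42 (2009).

\bibitem[Sta]{Sta} \emph{Stability for holomorphic spheres in rationally connected varieties}, preprint, arXiv:2612.51002.

\bibitem[Wu]{Wu} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\bibitem[Yan]{Yan} N. Yanagihara, \emph{Meromorphic solutions of some difference equations}, Funkcial. Ekvac. 23 (1980).

\end{thebibliography}

\end{document}
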